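# The Strong Atiyah Conjecture for GLₙ(ℤ), Out(Fₙ) and mapping class groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Strong Atiyah Conjecture over $\mathbb C$ for $\mathrm{GL}_n(\mathbb Z)$, $\mathrm{SL}_n(\mathbb Z)$, $\mathrm{Sp}_{2g}(\mathbb Z)$, the automorphism and outer automorphism groups of all finitely generated right-angled Artin groups, and the mapping class groups of all orientable surfaces of finite type. It was previously known for certain torsion-free subgroups of finite index. The main step is to prove the conjecture for all compact $p$-adic analytic groups, with torsion allowed. For mapping class groups we also prove a pro-$p$ Nielsen realisation theorem.

## 1. Introduction

Let $G$ be a group whose finite subgroups have bounded order, and let $\operatorname{lcm}(G)$ be the least common multiple of these orders. For a matrix $A$ over $\mathbb C[G]$, let $\operatorname{rk}_G(A)$ be its von Neumann rank. It can be computed in any countable subgroup containing the supports of the entries. The **Strong Atiyah Conjecture** (SAC) over $\mathbb C$ asserts that

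$$\operatorname{rk}_G(A)\in \frac1{\operatorname{lcm}(G)}\mathbb Z\qquad\text{for all }A$$

[Lü, Chapter 10]. This denominator is optimal, since the averaging idempotent of a finite subgroup $F$ has rank $1/|F|$.

### Previous results

SAC is known for free-by-elementary-amenable groups [Li], braid groups [LS, JZ], virtually compact special groups [Sc, JZ] and locally indicable groups [JL], among others. It is not known to pass to finite extensions. For torsion-free groups it implies the zero divisor conjecture in characteristic zero, whose analogue in positive characteristic was recently disproved [OAI, Iv].

Work of Farkas–Linnell [FL] and Jaikin-Zapirain [JZ] gives SAC for *torsion-free* compact $p$-adic analytic groups, and hence for a finite-index subgroup of $\mathrm{GL}_n(\mathbb Z)$. Fisher and Ng [FN] proved SAC for torsion-free principal congruence subgroups of mapping class groups and of $\mathrm{Out}(A_X)$, where $A_X$ is the right-angled Artin group on a finite graph $X$. For the full groups this gives the Weak Atiyah Conjecture, which says that the ranks have some common denominator. As they point out, SAC was open even for $\mathrm{GL}_n(\mathbb Z)$.

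### New results

Let $\Sigma^b_{g,n}$ be the connected oriented surface of genus $g$ with $n$ punctures and $b$ boundary components. Mapping classes preserve orientation and fix the boundary pointwise.

**Theorem A.** *The following groups satisfy the Strong Atiyah Conjecture over $\mathbb C$:*

1. *$\mathrm{Aut}(A_X)$ and $\mathrm{Out}(A_X)$ for every finite graph $X$, in particular $\mathrm{GL}_n(\mathbb Z)$, $\mathrm{Aut}(F_n)$ and $\mathrm{Out}(F_n)$;*
2. *$\mathrm{SL}_n(\mathbb Z)$ and $\mathrm{Sp}_{2g}(\mathbb Z)$;*
3. *the mapping class group and the pure mapping class group of $\Sigma^b_{g,n}$, for all $g,n,b\ge0$.*

For $b\geq1$ the group $\mathrm{Mod}(\Sigma^b_{g,n})$ is torsion-free. By Linnell's theorem [Li], its complex group algebra therefore embeds in a division ring.

Let $G$ be a compact $p$-adic analytic group, $H$ an open normal uniform subgroup, and $k$ a finite field of characteristic $p$. For a finitely generated $k[[G]]$-module $N$ put

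$$\operatorname{rank}_G N=\frac{\operatorname{rank}_{k[[H]]}N}{[G:H]}.$$

Let $\mathcal C_p$ be the class of profinite groups that have an open subgroup $U$, and a descending chain of closed normal subgroups $N_i$ of $U$ with trivial intersection, such that every $U/N_i$ is torsion-free and $p$-adic analytic. This class contains all compact $p$-adic analytic groups. It is closed under passing to closed subgroups and to finite extensions.

**Theorem B.**

1. *For $G$, $k$ and $N$ as above, $\operatorname{rank}_GN\in\frac1{\operatorname{lcm}(G)}\mathbb Z$.*
2. *Every group in $\mathcal C_p$ satisfies the Strong Atiyah Conjecture over $\mathbb C$.*

Part (1) is the analogue for Iwasawa algebras of Moody's solution of the Goldie rank conjecture for polycyclic-by-finite groups [Mo].

To apply Theorem B to a discrete group, one must show that completing it creates no finite $p$-subgroups of larger order. Such results are known for cohomologically good groups (see [BZ]), but we do not use goodness. For mapping class groups we prove the following instead.

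**Theorem C (pro-$p$ Nielsen realisation).** *Let $E$ be a pro-$p$ group with an open normal subgroup $\Pi$ that is the pro-$p$ completion of a closed orientable surface group of genus at least $2$. Suppose that $C_E(\Pi)=1$ and that $E$ acts trivially on $H^2(\Pi,\mathbb Z_p)$. Then $E$ is the pro-$p$ completion of a cocompact Fuchsian group $\Delta\le E$, and every finite subgroup of $E$ is conjugate into $\Delta$.*

For $\mathrm{GL}_n(\mathbb Z)$ and $\mathrm{Out}(F_n)$, comparing the earlier bounds at different primes already gives the correct odd part of the denominator, but leaves an extra factor $2^{\lfloor n/2\rfloor}$. For closed surfaces the gap is much larger. At each fixed prime the earlier bounds are exponential in $g$, whereas for $g\ge2$ every prime power dividing the true denominator is at most $84(g-1)$.

We do not prove SAC for arbitrary subgroups of these groups, nor for extended mapping class groups. For uncountable groups we use the definition of SAC displayed above. It agrees with the convention of [FN] for torsion-free groups.

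### Method

Suppose that $G$ is an analytic pro-$p$ group whose finite subgroups have order at most $p^a$. In §3 we construct a virtual mod $p$ representation $x$ of dimension exactly $p^a$ whose restriction to every finite subgroup is free. In §4 we construct an integer-valued Euler characteristic $\chi$ relative to the finite subgroups. We then show that

$$p^a\operatorname{rank}_GN=\chi(G,N\otimes x).$$

This is in the spirit of Brown's theorem on the denominators of Euler characteristics of groups [Br, Chapter IX].

## 2. Quoted results

A hat denotes pro-$p$ completion. Modules over completed group algebras are profinite, and their tensor products are completed. Besides standard homological algebra and surface topology, we use the following.

**(J) Approximation** [JZ]. Let $\Gamma$ be finitely generated, with a descending chain of normal subgroups $\Gamma_i$ of trivial intersection. Suppose that every $\Gamma/\Gamma_i$ is sofic, for example residually finite. Then $\operatorname{rk}_\Gamma(A)=\lim_i\operatorname{rk}_{\Gamma/\Gamma_i}(A)$ for every matrix $A$ over $\mathbb C[\Gamma]$.

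**(L) Lazard's theory** (see [DDMS, FL]). A compact $p$-adic analytic group $G$ of dimension $d$ has an open normal uniform subgroup $H$.

- The group $H$ is torsion-free. Its $p^j$-th powers form a uniform subgroup $H^{p^j}$ of index $p^{jd}$.
- The ring $k[[H]]$ is a Noetherian local domain of finite global dimension. Its graded ring with respect to the maximal ideal is the polynomial ring $\operatorname{Sym}(k\otimes H/H^p)$.
- If $\mathcal O$ is the ring of integers of a finite extension of $\mathbb Q_p$, then $\mathcal O[[G]]$ is Noetherian.
- An analytic pro-$p$ group has finitely many conjugacy classes of finite subgroups.

**(FN) Outer automorphism groups** [FN, Theorem 3.14 and the proofs of Theorem 4.6 and Corollary 4.7]. Let $\pi$ be a finitely generated right-angled Artin group, or a closed orientable surface group of genus at least $2$. Then $\mathrm{Out}(\pi)\to\mathrm{Out}(\widehat\pi)$ is injective. The kernel $T_1$ of $\mathrm{Out}(\widehat\pi)\to \mathrm{GL}(H_1(\pi,\mathbb Z_p))$ has a descending chain of closed subgroups $T_i$, normal in $\mathrm{Out}(\widehat\pi)$ and with trivial intersection, such that each $T_i/T_{i+1}$ is a finitely generated free $\mathbb Z_p$-module. For surface groups the filtration statement is due to Asada [As].

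It follows from (FN) that the kernel of $\mathrm{Out}(\widehat\pi)\to\mathrm{GL}(H_1(\pi,\mathbb Z/p^2))$ is torsion-free. Taking this kernel as $U$ shows that $\mathrm{Out}(\widehat\pi)\in\mathcal C_p$.

## 3. A virtual module that is free on small subgroups

Let $k$ be a finite field of characteristic $p$. For a finite group $Q$, let $\mathcal R(Q)$ be the Green ring: the Grothendieck ring of finite-dimensional $kQ$-modules with relations from direct sums only.

**Proposition 3.1.** *Let $Q$ be a finite $p$-group and $a\ge0$. There is $x\in \mathcal R(Q)$ such that*

$$x|_F=\frac{p^a}{|F|}[kF]\qquad\text{for every }F\le Q\text{ with }|F|\le p^a.$$

*Proof.* We use a weighted version of Jennings' filtration [Je]. Choose a central series $Q=Q_1>\dots>Q_{n+1}=1$ with factors of order $p$, and put $w_i=(p+1)^i$. Let $I_t$ be the span of the products

$$(h_1-1)\cdots(h_s-1),\qquad s\geq 0,\quad h_j\in Q_{i_j},\quad \textstyle\sum_j w_{i_j}\ge t.$$

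This is a multiplicative filtration of $kQ$ by ideals, with $I_t=kQ$ for $t\le0$ and $I_t=0$ for large $t$.

Choose any $g_i\in Q_i\setminus Q_{i+1}$ and put $z_i=g_i-1$. The classes of the $z_i$ in degrees $w_i$ generate the graded ring. They commute and have zero $p$-th powers, because $[Q,Q_i]$ and $g_i^p$ lie in $Q_{i+1}$ and $w_{i+1}>pw_i$. Counting dimensions, the graded ring is $k[\xi_1,\dots,\xi_n]/(\xi_1^p,\dots,\xi_n^p)$.

For $\alpha\in\{0,\dots,p-1\}^n$ put $|\alpha|=\sum\alpha_iw_i$. These numbers are pairwise distinct. The monomials $z^\alpha$ with $|\alpha|\ge t$, with their factors in any chosen order, form a basis of $I_t$. Define

$$D_\alpha=[kQ/I_{|\alpha|+1}]-[kQ/I_{|\alpha|}]\in\mathcal R(Q).$$

This does not depend on the choice of the $g_i$.

Let $F\le Q$ and $S=\{i:F\cap Q_i\ne F\cap Q_{i+1}\}$, so that $|F|=p^{|S|}$. Choose $g_i\in F$ for $i\in S$. Let $\beta$ range over the exponent vectors supported on $S$, and $\gamma$ over those supported on its complement. The $z^\beta$ form a basis of $kF$, and those with $|\beta|\ge t$ form a basis of $J_t=kF\cap I_t$. Using the basis $z^\beta z^\gamma$ of $kQ$, we obtain

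$$I_t=\bigoplus_\gamma J_{t-|\gamma|}z^\gamma,\qquad (kQ/I_t)|_F\cong\bigoplus_\gamma kF/J_{t-|\gamma|}.$$

The equation $|\alpha|-|\gamma|=|\beta|$ holds only when $\alpha=\beta+\gamma$. Hence

$$D_\alpha|_F=[kF/J_{|\beta|+1}]-[kF/J_{|\beta|}],\qquad\text{where }\beta=\alpha|_S. \tag{1}$$

The sum of the right-hand side over all $\beta$ telescopes to $[kF]$.

It remains to choose integer coefficients with uniform marginals, that is, a signed orthogonal array (compare [RS]). Put $u(t)=1+t+\dots+t^{p-1}$ and define integers $c_\alpha$ by

$$\sum_\alpha c_\alpha t^\alpha=\sum_{T\subseteq\{1,\dots,n\},\ |T|\le a}p^{a-|T|}\prod_{i\in T}\bigl(u(t_i)-p\bigr).$$

Suppose $|S|\le a$, and set $t_i=1$ for $i\notin S$. Only the terms with $T\subseteq S$ survive, and their sum is $p^{a-|S|}\prod_{i\in S}u(t_i)$. So $\sum_{\alpha|_S=\beta}c_\alpha=p^{a-|S|}$ for every $\beta$. By (1), the element $x=\sum c_\alpha D_\alpha$ has the required property. ∎

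## 4. An Euler characteristic relative to finite subgroups

In this section $G$ is a pro-$p$ group with a torsion-free open normal subgroup $H$, such that $k$ has a finite resolution by finitely generated free $k[[H]]$-modules. Unadorned tensor products are over $k$, with the diagonal action. We write $N_U$ for coinvariants.

The first lemma is a simplicial form of Serre's tensor induction argument. Related complexes were constructed by Symonds [Sy].

**Lemma 4.1.** *There is a bounded complex $C$ of $k[[G]]$-modules in non-negative degrees, with an augmentation $C\to k$, such that:*

1. *each $C_m$ is a direct summand of $k[[X_m]]$, for a profinite $G$-set $X_m$ on which $H$ acts freely;*
2. *the augmentation is a chain homotopy equivalence over every finite subgroup of $G$.*

*Proof.* Let $P\to k$ be a resolution of length $d$ by finitely generated free $k[[H]]$-modules. Let $K$ be the simplicial module associated to $P$ by the Dold–Kan correspondence [We, §8.4]. Thus

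$$K_m=\bigoplus_{[m]\twoheadrightarrow[i]}P_i=k[[Z_m]],$$

where $Z_m$ is a finite disjoint union of copies of $H$.

Put $n=[G:H]$. A left transversal of $H$ defines an embedding $G\to H\wr S_n$. Through it, $G$ acts on the simplicial module $T$ given by $T_m=K_m^{\otimes n}=k[[Z_m^n]]$. Different transversals give isomorphic augmented simplicial modules, and $H$ acts freely on $Z_m^n$. Let $C$ be the normalised chain complex of $T$. Each $C_m$ is a summand of $T_m$, which gives (1).

If $m>nd$, then any $n$ monotone surjections $[m]\to[i_j]$ with $i_j\le d$ all identify some common pair of consecutive elements. So $T_m$ is degenerate and $C_m=0$.

The map $P\to k$ is a homotopy equivalence of complexes of profinite vector spaces. Hence $K\to k$ is a simplicial homotopy equivalence over $k$. Any functor applied degreewise preserves simplicial homotopies, so $T\to k$ is an $S_n$-equivariant homotopy equivalence. A finite subgroup $F$ acts freely on $G/H$, so there is an $F$-invariant transversal. For that transversal $F$ maps into $S_n$. This gives (2). ∎

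For $H\le U\le G$ and a $k[[U]]$-module $N$, define

$$h_i(U,N)=H_i\bigl((C\otimes N)_U\bigr).$$

Call an exact sequence $0\to N'\to N\to N''\to0$ *admissible* if $N'_F\to N_F$ is injective for every finite $F\le U$. A sequence that splits over every finite subgroup is admissible.

**Lemma 4.2.**

1. *We have $h_0(U,N)=N_U$ and $h_i(H,N)=H_i(H,N)$. Also $h_i(U,N)=0$ for large $i$.*
2. *An admissible sequence induces a long exact sequence in $h_*(U,-)$.*
3. *If $F\le U$ is finite and $W$ is a $kF$-module, then $h_i(U,\operatorname{Ind}_F^UW)=0$ for $i>0$.*
4. *If $H\le U'\le U$, then $h_i(U,N\otimes k[U/U'])\cong h_i(U',N)$.*
5. *If $H_i(F,N)=0$ for all $i>0$ and all finite $F\le U$, then $H_i(U,N)=0$ for large $i$.*

*Proof.* Part (1) holds because $C$ is a bounded projective resolution over $k[[H]]$. Part (4) is the tensor identity for induced modules. The same identity gives $(C\otimes\operatorname{Ind}_F^UW)_U=(C\otimes W)_F$, so (3) follows from Lemma 4.1(2).

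For (2), it suffices to show that $(k[[X]]\otimes N')_U\to(k[[X]]\otimes N)_U$ is injective whenever $X$ is a profinite $U$-set with finite stabilisers. Let $A\to A'$ be the Pontryagin dual of $N'\to N$. It is surjective on the fixed points of every finite subgroup. We must lift any continuous $U$-map $f\colon X\to A'$ to $A$.

Given $x\in X$, lift $f(x)$ to an element $v\in A$ fixed by the stabiliser of $x$. Choose a finite quotient $U$-set $\bar X$ through which $f$ factors, and in which the stabiliser of $\bar x$ fixes $v$. The map $u\bar x\mapsto uv$ lifts $f$ on an invariant clopen neighbourhood of $x$. Finitely many such sets cover $X$, and we may make them disjoint. This proves (2).

For (5), map a free module onto $N$. The resulting sequence is admissible, and its kernel again satisfies the hypothesis. Dimension shifting gives $H_i(U,N)\cong h_i(U,N)$ for all $i$. ∎

For the rest of this section, $G$ is analytic and $H$ is uniform.

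**Lemma 4.3.** *Let $F\le G$ be finite, and let $B$ be the ring of elements of $k[[H]]$ that commute with $F$. Every finitely generated $k[[H]]$-module $N$ is a Noetherian $B$-module.*

*Proof.* Let $q>|F|$ be a power of $p$. Let $\exp\colon\mathfrak h\to H$ be the conjugation-equivariant bijection from the Lie lattice of $H$. It suffices to prove the lemma with $H$ replaced by some $H^{p^j}$. By the Campbell–Hausdorff formula, we may therefore assume that

$$\exp(X+Y)\equiv\exp X\exp Y\pmod{H^q}.$$

Let $\mathfrak m$ be the maximal ideal of $k[[H]]$, and let $k[\mathfrak h]$ be the abstract group algebra of the additive group $\mathfrak h$. Since $H^q\subseteq1+\mathfrak m^q$, the linear extension $e\colon k[\mathfrak h]\to k[[H]]$ of $\exp$ is multiplicative modulo $\mathfrak m^q$. It is also $F$-equivariant.

Let $\xi_X$ be the class of $\exp X-1$ in $\mathfrak m/\mathfrak m^2$. For $1\le j\le|F|$, apply $e$ to the $j$-th elementary symmetric function of the elements $[fX]-1$, $f\in F$. The result lies in $B\cap\mathfrak m^j$. Its class modulo $\mathfrak m^{j+1}$ is the $j$-th elementary symmetric function of the $\xi_{fX}$.

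Let $S$ be the $k$-algebra generated by these classes, as $X$ runs through a basis of $\mathfrak h$. The corresponding $\xi_X$ are integral over $S$. So $\operatorname{gr}k[[H]]$, and hence $\operatorname{gr}N$, is a finite module over the Noetherian ring $S\subseteq\operatorname{gr}B$.

For any $B$-submodule $N'\le N$, the $S$-module $\operatorname{gr}N'$ is thus finitely generated. The ring $B$ is complete and the filtration of $N$ is separated. By successive approximation, lifts of homogeneous generators generate $N'$ over $B$. ∎

**Proposition 4.4.** *If $N$ is a finitely generated $k[[U]]$-module, then every $h_i(U,N)$ is finite-dimensional.*

*Proof.* Let $F\le U$ be finite, with $B$ as in Lemma 4.3. The bar complex computing $H_1(F,N)$ consists of finite powers of $N$, and its differentials are $B$-linear. So $H_1(F,N)$ is a finitely generated $B$-module.

Choose cycles representing generators, and let $W_F\le N$ be the finite-dimensional $kF$-module generated by their coordinates. The map

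$$H_1(F,\operatorname{Ind}_F^UW_F)\to H_1(F,N)$$

is $B$-linear and its image contains the generators, so it is onto.

Let $Y$ be the direct sum of a finitely generated free module mapping onto $N$ and the modules $\operatorname{Ind}_F^UW_F$, one for each of the finitely many conjugacy classes of finite subgroups. Then $H_1(F,Y)\to H_1(F,N)$ is onto for all finite $F$. Hence $0\to N'\to Y\to N\to0$ is admissible, where $N'$ is the kernel. The module $N'$ is finitely generated because $k[[U]]$ is Noetherian.

By Lemma 4.2, $h_i(U,N)$ embeds in $h_{i-1}(U,N')$ for $i\ge1$. Since $h_0(U,N)=N_U$ is finite-dimensional, induction on $i$ finishes the proof. ∎

For finitely generated $N$ we can now define

$$\chi(U,N)=\sum_i(-1)^i\dim_kh_i(U,N)\in\mathbb Z.$$

This is additive on admissible sequences. A finite free resolution of $N$ over $k[[H]]$ shows that $\chi(H,N)=\operatorname{rank}_{k[[H]]}N$. For $y\in\mathcal R(U/H)$, define $\chi(U,N\otimes y)$ by linearity.

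The next argument is of the kind used for relative Grothendieck rings [Dr].

**Lemma 4.5.** *If $y\in\mathcal R(U/H)$ restricts to zero on every finite subgroup of $U$, then $\chi(U,N\otimes y)=0$.*

*Proof.* We induct on $[U:H]$. If some finite subgroup maps onto $U/H$, then it maps isomorphically and $y=0$. Otherwise every finite subgroup lies in one of the maximal subgroups $U_1,\dots,U_m$ of $U$ that contain $H$.

Fix $i$, and let $V_j$ be the indecomposable $j$-dimensional module of $U/U_i\cong\mathbb Z/p$. Let $K_i$ be the direct sum of the exact complexes

$$0\to V_{j-1}\to V_j\to k\to0,\qquad 2\le j\le p.$$

It is contractible over $U_i$, which acts trivially. The alternating sum of its terms is $\pm([k[U/U_i]]-p)$.

The complex $K_1\otimes\dots\otimes K_m$ is therefore contractible over every finite subgroup. Its tensor product with any finitely generated module breaks into admissible short exact sequences. Hence

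$$\chi\Bigl(U,\;N\otimes y\cdot\prod_{i=1}^m\bigl([k[U/U_i]]-p\bigr)\Bigr)=0.$$

The product is $(-p)^m$ plus an integer combination of classes $[k[U/U']]$ with $H\le U'<U$. These classes contribute zero, by Lemma 4.2(4) and induction. So $(-p)^m\chi(U,N\otimes y)=0$. ∎

## 5. Proof of Theorem B

### Part (1)

Suppose first that $G$ is pro-$p$, and let $p^a=\operatorname{lcm}(G)$. Finite subgroups of $G$ embed in $Q=G/H$. Take $x\in\mathcal R(Q)$ from Proposition 3.1. Then $|Q|x-p^a[kQ]$ restricts to zero on every finite subgroup of $G$. Lemmas 4.5 and 4.2(4) give

$$|Q|\,\chi(G,N\otimes x)=p^a\chi(H,N)=p^a\operatorname{rank}_{k[[H]]}N.$$

Thus $p^a\operatorname{rank}_GN=\chi(G,N\otimes x)$ is an integer.

In general, let $P\ge H$ be a Sylow pro-$p$ subgroup of $G$. Then $\operatorname{rank}_GN=\operatorname{rank}_PN/[G:P]$. For a prime $\ell\ne p$, a Sylow pro-$\ell$ subgroup meets $H$ trivially, so it is finite of order the $\ell$-part of $[G:P]$. Hence $[G:P]\operatorname{lcm}(P)$ divides $\operatorname{lcm}(G)$, and (1) follows.

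### Part (2) for analytic groups

The comparison of ranks below goes back to Harris [Ha] and Farkas–Linnell [FL]. Put $H_j=H^{p^j}$ and $d=\dim G$. We claim that every finitely generated $k[[G]]$-module $N$ satisfies

$$\limsup_j\frac{\dim_kN_{H_j}}{[G:H_j]}\le\operatorname{rank}_GN. \tag{2}$$

Indeed, $N$ has a free $k[[H]]$-submodule with torsion quotient. That quotient is an image of a finite sum of modules $k[[H]]/k[[H]]f$ with $f\neq0$. The $H_j$-coinvariants of such a module have dimension at most

$$\dim_k k[\xi_1,\dots,\xi_d]/(\operatorname{gr}f,\xi_1^{p^j},\dots,\xi_d^{p^j})=O(p^{j(d-1)}).$$

The estimate follows by counting monomials not divisible by the leading monomial of $\operatorname{gr}f$. This proves (2).

Let $A$ be an $m\times n$ matrix over $\mathbb C[G]$. The field generated by its coefficients embeds in a finite extension $K$ of $\mathbb Q_p$. Let $\mathcal O$ be the ring of integers of $K$, with uniformiser $\varpi$ and residue field $k$. After scaling, $A$ is a matrix over $\Lambda=\mathcal O[[G]]$.

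Let $M$ be $\Lambda^n/\Lambda^mA$ modulo its $\varpi$-torsion, and let $M'$ be the kernel of $\Lambda^n\to M$. Put

$$a_j=\frac{\dim_K (K\otimes_{\mathcal O} M_{H_j})}{[G:H_j]},\qquad a_j'=\frac{\dim_K(K\otimes_{\mathcal O} M'_{H_j})}{[G:H_j]}.$$

Apply (J) to the subgroup generated by the supports of the entries of $A$. Since ranks of finite matrices are unchanged by field embeddings, we get $a_j\to n-\operatorname{rk}_G(A)$.

Let $r=\operatorname{rank}_G(M/\varpi M)$. The sequence

$$0\to M'/\varpi M'\to k[[G]]^n\to M/\varpi M\to0$$

is exact. So (2) gives $\limsup a_j\le r$ and $\limsup a_j'\le n-r$. On the other hand, $a_j+a_j'\ge n$ by right exactness of coinvariants. Therefore $a_j\to r$. By part (1),

$$\operatorname{rk}_G(A)=n-r\in\frac1{\operatorname{lcm}(G)}\mathbb Z.$$

### Part (2) in general

Let $G\in\mathcal C_p$, with $U$ and $N_i$ as in the definition. Replace $U$ by its normal core, and then replace $N_i$ by the intersection of the finitely many conjugates of $N_i\cap U$. We may thus assume that all these subgroups are normal in $G$. Each $G/N_i$ is analytic, and its finite subgroups embed in $G/U$.

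For $L\le G/U$, consider the sections $L\to G$ that are homomorphisms modulo $N_i$. They form a descending sequence of closed subsets of the compact space $G^L$. If all these sets are non-empty, then $L$ lifts to a subgroup of $G$. There are only finitely many $L$, so $\operatorname{lcm}(G/N_i)$ divides $\operatorname{lcm}(G)$ for large $i$.

By (J) and the analytic case, $\operatorname{rk}_G(A)=\lim\operatorname{rk}_{G/N_i}(A)$ lies in the closed set $\frac1{\operatorname{lcm}(G)}\mathbb Z$. ∎

**Corollary 5.1.** *Let $\Gamma$ be a group. Suppose that for every prime $p$ it embeds in some $G_p\in\mathcal C_p$ whose finite $p$-subgroups all have order dividing $\operatorname{lcm}(\Gamma)$. Then $\Gamma$ satisfies SAC over $\mathbb C$.*

*Proof.* By Theorem B, $\operatorname{rk}_\Gamma(A)=\operatorname{rk}_{G_p}(A)$ is rational, and the $p$-part of its denominator divides $\operatorname{lcm}(\Gamma)$. This holds for every $p$. ∎

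## 6. Proof of Theorem A(1) and A(2)

For a prime $p$, put $m=\lfloor n/(p-1)\rfloor$ and let $M_p(n)$ be the $p$-part of $p^mm!$. This is Minkowski's bound. The following lemma is classical; see [Se2] for the character argument.

**Lemma 6.1.** *The order of a finite $p$-subgroup $P\le\mathrm{GL}_n(\mathbb Q_p)$ divides $M_p(n)$. The group $\mathrm{Aut}(F_n)$ has a subgroup of order $M_p(n)$ that acts faithfully on $\mathbb Z^n$.*

*Proof.* The $p$-power cyclotomic polynomials are irreducible over $\mathbb Q_p$. So the characteristic polynomial of an element of $P$ is a product of them, and a non-identity element has trace $n-py$ for an integer $1\le y\le m$. The virtual character $\prod_{y=1}^m(\operatorname{tr}-n+py)$ vanishes off the identity, where its value is $p^mm!$. Its average over $P$ is an integer, so $|P|$ divides $p^mm!$.

For the second claim, take $m$ copies of the graph with two vertices and $p$ parallel edges. Wedge them at a vertex, together with $n-m(p-1)$ circles. The group $\mathbb Z/p\wr S_m$ acts on this graph of rank $n$. It fixes the base point and acts faithfully on $H_1$. Take a Sylow $p$-subgroup. ∎

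### Right-angled Artin groups

Let $X$ have $n\geq 1$ vertices. Write $v\le w$ if $\operatorname{lk}(v)\subseteq\operatorname{st}(w)$. This is a preorder, and each of its equivalence classes $V_1,\dots,V_s$ spans a complete or an edgeless graph [CV]. A vertex outside $V_i$ is adjacent to all or none of $V_i$.

Put $n_i=|V_i|$, and let $W$ be the group of permutations of the classes induced by $\mathrm{Aut}(X)$. Numbering the vertices within each class lifts $W$ to a subgroup of $\mathrm{Aut}(X)$.

By Laurence's theorem [La], $\mathrm{Aut}(A_X)$ is generated by graph automorphisms, inversions, partial conjugations, and transvections $v\mapsto vw$ with $v\le w$. Its image in $\mathrm{GL}_n(\mathbb Z_p)$ therefore lies in the closed subgroup

$$\mathcal U\rtimes\Bigl(\prod_i\mathrm{GL}_{n_i}(\mathbb Z_p)\rtimes W\Bigr).$$

Here $\mathcal U$ consists of the maps that add to each vertex a combination of strictly larger vertices. It is unipotent, hence torsion-free.

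Let $G_p\in\mathcal C_p$ be the closure of $\mathrm{Out}(A_X)$ in $\mathrm{Out}(\widehat{A_X})$. By (FN), a finite subgroup of $G_p$ embeds in the displayed group, and hence in its quotient by $\mathcal U$. So the order of a finite $p$-subgroup divides $|W|\prod_iM_p(n_i)$.

Conversely, choose a group $P_t$ of order $M_p(t)$ for each $t$, as in Lemma 6.1. Let $P_{n_i}$ act on the free or free abelian group $\langle V_i\rangle$, fixing the other vertices. This gives a subgroup $\prod_iP_{n_i}\rtimes W$ of $\mathrm{Aut}(A_X)$. It acts faithfully on the abelianisation, so it embeds in $\mathrm{Out}(A_X)$. Corollary 5.1 now applies to $\mathrm{Out}(A_X)$.

The map $\mathrm{Aut}(A_X)\to\mathrm{Out}(A_X*\mathbb Z)$, $\varphi\mapsto[\varphi*\mathrm{id}]$, is injective, since only the identity centralises $\mathbb Z$ and normalises $A_X$. The same argument applies to the closure of its image in $\mathrm{Out}(\widehat{A_X*\mathbb Z})$. This proves Theorem A(1).

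### Special linear and symplectic groups

We apply Corollary 5.1 with $G_p=\mathrm{SL}_n(\mathbb Z_p)$ or $\mathrm{Sp}_{2g}(\mathbb Z_p)$.

For odd $p$, the bound of Lemma 6.1 is attained in $\mathrm{SL}_n(\mathbb Z)$. It is also attained in $\mathrm{Sp}_{2g}(\mathbb Z)$. Indeed, $\mathbb Z/p$ acts faithfully on the homology of the curve $y^2=x^p-1$, so $\mathbb Z/p\wr S_m\le\mathrm{Sp}_{2g}(\mathbb Z)$ for $m=\lfloor 2g/(p-1)\rfloor$.

For $p=2$, note that $\mathrm{SL}_n(\mathbb Z)$ contains an index two subgroup of $\{\pm1\}\wr S_n$, and that $\mathrm{Sp}_{2g}(\mathbb Z)$ contains $\mathbb Z/4\wr S_g$. So the next lemma completes the proof of Theorem A(2).

**Lemma 6.2.** *Let $P$ be a finite $2$-group.*

1. *If $P\le\mathrm{GL}_n(\mathbb Q_2)$ has order $M_2(n)$, then it contains an element of determinant $-1$.*
2. *If $P\le\mathrm{Sp}_{2g}(\mathbb Q_2)$, then $|P|$ divides $4^gg!$.*

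*Proof.* We induct on the dimension $n$, where $n=2g$ in (2).

Suppose that $P$ has a non-cyclic abelian normal subgroup. The involutions in that subgroup have at least two simultaneous eigenspaces $V_i$, which $P$ permutes. In case (2) these spaces are orthogonal and non-degenerate. Let $P_0$ be the kernel of the permutation action, and $P_i$ its image in $\mathrm{GL}(V_i)$.

Only spaces of equal dimension are permuted. So $[P:P_0]\prod(\dim V_i)!$ divides $n!$, and in case (2), $[P:P_0]\prod(\frac12\dim V_i)!$ divides $g!$. Now (2) follows by induction. In (1), equality of orders forces $P_0=\prod P_i$ and $|P_i|=M_2(\dim V_i)$, so induction again applies.

Otherwise $P$ has a cyclic subgroup of index at most $2$ [Go, Theorem 5.4.10]. An element of order $2^j$ requires $2^{j-1}\le n$, so $|P|\le4n$. We have $4n<M_2(n)$ for $n\ge3$, and $8g\le4^g$ for $g\ge2$. The case $n=1$ is clear. For $n=2$ we need only exclude $\mathbb Z/8$ and $Q_8$. The first is excluded by $2^{j-1}\le n$. The second is excluded because Hamilton's quaternions form a division algebra over $\mathbb Q_2$. ∎

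## 7. Proof of Theorem C

### Preliminaries

**Lemma 7.1.** *Let $\Delta$ be a cocompact Fuchsian group with a torsion-free normal subgroup of $p$-power index. Open subgroups of $\widehat\Delta$ have trivial centraliser. An automorphism of $\widehat\Delta$ that fixes an open subgroup pointwise is trivial.*

*Proof.* Let $V$ be any sufficiently small open normal subgroup. The group $\widehat\Delta/V$ acts faithfully on the closed hyperbolic surface $\mathbb H^2/(\Delta\cap V)$, and hence on its first homology $H_1(V,\mathbb Z_p)$. So an element centralising an open subgroup lies in every small $V$, and is trivial. If $\varphi$ fixes an open normal subgroup pointwise, then each $g^{-1}\varphi(g)$ centralises that subgroup. ∎

Let $E$ and $\Pi$ be as in Theorem C. Put $\Lambda=\mathbb Z_p[[E]]$, with augmentation $\varepsilon$, augmentation ideal $I$ and maximal ideal $\mathfrak m$. We use three facts.

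**(D)** The group $\Pi$ is a Poincaré duality pro-$p$ group of dimension $2$, and its closed subgroups of infinite index are free pro-$p$ [Se1, I.4.5]. The groups $\operatorname{Ext}^*_\Lambda(-,\Lambda)$ can be computed over $\mathbb Z_p[[\Pi]]$, with coefficients in $\mathbb Z_p[[\Pi]]$. So $\operatorname{Ext}^i_\Lambda(\mathbb Z_p,\Lambda)$ vanishes for $i\ne2$, and equals $H^2(\Pi,\mathbb Z_p)\cong\mathbb Z_p$ for $i=2$. By hypothesis, $E$ acts trivially on it.

**(T)** Let a finite group $F$ act on a second countable profinite space $X$, fixing a point $x_0$ and acting freely elsewhere. Then the maps $\mathbb Z_px_0\to\mathbb Z_p[[X]]\to\mathbb Z_p$ induce isomorphisms on Tate cohomology $\widehat H^*(F,-)$.

Indeed, $X\setminus\{x_0\}$ is a disjoint union of invariant compact open sets $X_i$. So $\mathbb Z_p[[X]]/\mathbb Z_px_0=\prod\mathbb Z_p[[X_i]]$, which is induced from the trivial subgroup.

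**(P)** Let $M$ be a $\mathbb Z_p$-torsion-free $\Lambda$-module whose Tate cohomology vanishes on all finite subgroups. Then $\operatorname{Tor}^\Lambda_i(\mathbb F_p,M)=H_i(E,M/pM)$ vanishes for large $i$, by Lemma 4.2(5). If $M$ is of type $\mathrm{FP}_\infty$, its minimal free resolution is therefore finite.

### Step 1. Elements of order $p$

*The elements of order $p$ lie in finitely many conjugacy classes, and each such element $x$ satisfies $C_\Pi(x)=1$.*

We may treat one coset of $\Pi$ at a time. So in this step assume that $E=\Pi\rtimes\langle x\rangle$. Let $E$ act by conjugation on

$$S=\{y\in\Pi x:y^p=1\}.$$

Every non-trivial finite subgroup is $\langle y\rangle$ for a unique $y\in S$. It fixes $y$ and acts freely on the rest of $S$. By (T), fact (P) applies to $J=\ker(\mathbb Z_p[[S]]\to\mathbb Z_p)$. Hence, for a fixed large $n$, the group $H_n(E,\mathbb F_p[[S]])\cong H_n(E,\mathbb F_p)$ is finite.

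Every non-empty invariant clopen set $S'\subseteq S$ contributes a non-zero summand to this group. To see this, take $y\in S'$ and note that the composite

$$H_n(\langle y\rangle,\mathbb F_p)\to H_n(E,\mathbb F_p[[S']])\to H_n(E/\Pi,\mathbb F_p)$$

is an isomorphism. It follows that $S$ has finitely many orbits.

By Shapiro's lemma, each $H_n(C_\Pi(y)\times\langle y\rangle,\mathbb F_p)$ is finite. By the Künneth formula, $C_\Pi(y)$ is then finitely generated. It has infinite index in $\Pi$, by Lemma 7.1 and $C_E(\Pi)=1$, so it is free. Thus $\mathbb Z_p[[S]]$ and $J$ are of type $\mathrm{FP}_\infty$.

By (P), $\operatorname{RHom}_\Lambda(J,\Lambda)$ is a bounded complex of free right modules. Its Tate hypercohomology over $\langle x\rangle$ vanishes. Using (D), we get

$$\widehat H^1\bigl(\langle x\rangle,\operatorname{RHom}_\Lambda(\mathbb Z_p[[S]],\Lambda)\bigr)\cong\widehat H^{-1}(\langle x\rangle,\mathbb Z_p)=0. \tag{3}$$

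Suppose that $Z=C_\Pi(x)$ is non-trivial, and put $N=Z\times\langle x\rangle$. Since $Z$ is free of finite positive rank, $H^*(N,\mathbb Z_p[[N]])$ is a module $D$ concentrated in degree $1$, and $D/pD\ne0$. The central element $x$ acts trivially on $D$. The orbit $E/N\subseteq S$ contributes to the complex in (3) a direct summand

$$D\otimes_{\mathbb Z_p[[N]]}\Lambda,\qquad\text{placed in degree }1.$$

We claim that $D$ is an $\langle x\rangle$-direct summand of this module. The group $Z$ acts freely on the profinite space $\langle x\rangle\backslash E/\langle x\rangle$. Indeed, $ze=x^iex^j$ implies $(x^{-i}z)^p=1$, and so $z=1$. Free actions of profinite groups on profinite spaces admit continuous sections [RZ, §5.6]. So there is a continuous $Z$-map $\rho_0$ from this space to $Z$, with $\rho_0(1)=1$.

Combining $\rho_0$ with the projection $E\to\langle x\rangle$ gives a retraction $E\to N$. It commutes with left multiplication by $N$ and with right multiplication by $x$. This proves the claim.

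The group in (3) therefore contains $\widehat H^0(\langle x\rangle,D)=D/pD\ne0$, a contradiction. So $Z=1$.

### Step 2. Maximal finite subgroups

We return to the original group $E$. If $F\ne1$ is finite, then $[N_\Pi(F),F]\subseteq F\cap\Pi=1$. By Step 1, $N_\Pi(F)=1$, so $N_E(F)$ is finite. In particular, non-trivial maximal finite subgroups are self-normalising.

Distinct maximal finite subgroups intersect trivially. Otherwise, choose a distinct pair $F,F'$ with $K=F\cap F'\neq 1$ as large as possible. Let $F''$ be a maximal finite subgroup containing $N_E(K)$. Normalisers grow in finite $p$-groups, so $F''$ meets both $F$ and $F'$ in subgroups larger than $K$. Then $F=F''=F'$, a contradiction.

By Step 1, the non-trivial maximal finite subgroups now lie in finitely many conjugacy classes. Let $F_1,\dots,F_r$ be representatives, of orders $m_1,\dots,m_r$. Every non-trivial finite subgroup fixes exactly one point of $X=\bigsqcup_jE/F_j$, and acts freely elsewhere.

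### Step 3. The relative relation module is free of rank one

Let $\bar E$ be the quotient of $E$ by the closed normal subgroup generated by the $F_j$. Lift a minimal generating set of $\bar E$ to elements $y_1,\dots,y_d\in E$. These elements and the $F_j$ generate $E$, since they generate its Frattini quotient.

Let $I_j$ be the augmentation ideal of $\mathbb Z_p[F_j]$. There is an exact sequence

$$0\to L\to Y=\Lambda^d\oplus\bigoplus_j\Lambda I_j\xrightarrow{\ \theta\ }I\to0,\qquad \theta(\lambda_i;\mu_j)=\sum_i\lambda_i(y_i-1)+\sum_j\mu_j. \tag{4}$$

Compare the sequences

$$0\to\bigoplus_j\Lambda I_j\to\Lambda^r\to\mathbb Z_p[[X]]\to0\qquad\text{and}\qquad 0\to I\to\Lambda\to\mathbb Z_p\to0.$$

By (T), $\theta$ induces isomorphisms on the Tate cohomology of every finite subgroup. By (P), $L$ has a finite resolution by finitely generated free modules.

The module $Y$ is free over $\mathbb Z_p[[\Pi]]$. So for $i\ge1$ we have $\operatorname{Ext}^i(Y,\Lambda)=0$ and

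$$\operatorname{Ext}^i(L,\Lambda)=\operatorname{Ext}^{i+2}(\mathbb Z_p,\Lambda)=0.$$

Hence $L$ is free of finite rank. Write $M^*=\operatorname{Hom}_\Lambda(M,\Lambda)$. Dualising (4) and using (D) gives an exact sequence of right modules

$$0\to\Lambda\to Y^*\to L^*\to\mathbb Z_p\to0. \tag{5}$$

Since $H^1(F_j,\Lambda)=0$, every homomorphism $\Lambda I_j\to\Lambda$ is a right multiplication. Thus $(\Lambda I_j)^*=\Lambda/\sigma_j\Lambda$, where $\sigma_j=\sum_{f\in F_j}f$.

If $(\lambda_i;\mu_j)\in L$, then passing to the Frattini quotient of $\bar E$ shows that every $\lambda_i$ lies in $\mathfrak m$. So every element of $Y^*$ maps $L$ into $\mathfrak m$. By (5), $L^*/L^*\mathfrak m\cong\mathbb F_p$, and $L$ has rank one.

Fix a generator $(\lambda_i;\mu_j)$ of $L$. Since $E$ acts trivially on the last term of (5), we obtain an exact sequence

$$0\to\Lambda\to\Lambda^d\oplus\bigoplus_j\Lambda/\sigma_j\Lambda\to I\to0,\qquad(\alpha_i;\beta_j)\mapsto\sum_i\lambda_i\alpha_i+\sum_j\mu_j\beta_j. \tag{6}$$

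In particular, the $\lambda_i$ and $\mu_j$ generate $I$ as a right ideal. Counting $\mathbb Z_p[[\Pi]]$-ranks in (4) gives the Riemann–Hurwitz formula

$$\frac{\chi(\Pi)}{[E:\Pi]}=2-d-\sum_j\Bigl(1-\frac1{m_j}\Bigr), \tag{7}$$

where $\chi$ now denotes the ordinary Euler characteristic.

Fix $j$, and consider Tate cohomology for the right action of $F_j$. We have $\sigma_i\Lambda\cong\mathbb Z_p[[F_i\backslash E]]$. So by (T), the inclusion of $\mathbb Z_p[F_j]/(\sigma_j)$ in the middle term of (6) induces isomorphisms on Tate cohomology. By (6), so does the map

$$\mathbb Z_p[F_j]/(\sigma_j)\to I,\qquad\beta\mapsto\mu_j\beta.$$

In degree $-1$ this is an isomorphism

$$\mathbb Z/m_j\longrightarrow\widehat H^{-1}(F_j,I)=\Lambda I_j/II_j\cong F_j^{\mathrm{ab}},\qquad1\mapsto[\mu_j].$$

Thus $F_j$ is cyclic, say $F_j=\langle c_j\rangle$. Write $\mu_j=\nu_j(c_j-1)$. The class $[\mu_j]=\varepsilon(\nu_j)[c_j-1]$ is a generator, so $e_j=\varepsilon(\nu_j)$ is a unit of $\mathbb Z_p$.

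### Step 4. The surface relation

Let $\Phi$ be the free pro-$p$ group on letters $Y_i,C_j$, mapping to $y_i,c_j$. We have

$$\sum_i\lambda_i(y_i-1)+\sum_j\nu_j(c_j-1)=0.$$

By the exact sequence for the relation module [NSW, §5.6], there is $w\in\ker(\Phi\to E)$ whose Fox derivatives, evaluated in $\Lambda$, are $(\lambda_i;\nu_j)$. Its exponent sums are $\varepsilon(\lambda_i)=0$ and $e_j$. Writing $\gamma_n$ for the lower central series, we therefore have

$$w\equiv\prod_{i<l}[Y_i,Y_l]^{b_{il}}\prod_jC_j^{e_j}\quad\text{modulo }\gamma_3(\Phi)\prod_j[C_j,\Phi],$$

for an alternating matrix $(b_{il})$ over $\mathbb Z_p$.

Consider the natural map from $I$ onto the Frattini quotient $\mathbb F_p^d$ of $\bar E$. It kills the $\mu_j$. Differentiating the displayed expression shows that it sends $\lambda_i$ to $-\sum_lb_{il}y_l$. By (6) these vectors span $\mathbb F_p^d$. So $(b_{il})$ is invertible, $d=2h$ is even, and the form has a symplectic basis.

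Change the $y_i$ accordingly, and replace $c_j$ by $c_j^{e_j}$. We obtain generators $a_i,b_i,c_j$ of $E$ such that

$$z:=\prod_{i=1}^h[a_i,b_i]\prod_{j=1}^rc_j\ \in\ \gamma_3(E)\prod_j[c_j,E].$$

After replacing the $c_j$ by suitable conjugates, we have $z\in\gamma_3(E)$.

We finish by successive approximation, as in the classification of Demushkin groups. Suppose that $z\in\gamma_{n+1}(E)$ with $n\ge2$. Replace $a_i,b_i,c_j$ by $a_iu_i,\ b_iv_i,\ g_j^{-1}c_jg_j$, where $u_i,v_i,g_j\in\gamma_n(E)$. Modulo $\gamma_{n+2}(E)$, this multiplies $z$ by

$$\prod_i[u_i,b_i][a_i,v_i]\prod_j[c_j,g_j].$$

Every element of $\gamma_{n+1}(E)/\gamma_{n+2}(E)$ has this form, because the $a_i,b_i,c_j$ generate $E$. So we can arrange that $z\in\gamma_{n+2}(E)$. In the limit we obtain generators with $z=1$, where each $c_j$ generates a conjugate of $F_j$.

These generators define a homomorphism $\psi$ with dense image from

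$$\Delta=\Bigl\langle a_i,b_i,c_j\Bigm|c_j^{m_j},\ \prod_i[a_i,b_i]\prod_j c_j\Bigr\rangle$$

to $E$. By (7), $\chi(\Delta)=\chi(\Pi)/[E:\Pi]<0$, so $\Delta$ is a cocompact Fuchsian group.

Every torsion element of $\Delta$ is conjugate into some $\langle c_j\rangle$, on which $\psi$ is injective. Hence $\Delta_0=\psi^{-1}(\Pi)$ is torsion-free. It has index $[E:\Pi]$, so it is a surface group of the same genus as $\Pi$. The surjection $\widehat{\Delta_0}\to\Pi$ is an isomorphism, since finitely generated profinite groups are Hopfian.

As $\Delta/\Delta_0\cong E/\Pi$ is a $p$-group, it follows that $\widehat\Delta\cong E$. The group $\Delta$ embeds in $E$ because $\Delta_0$ is residually $p$. By Step 2, every finite subgroup of $E$ is conjugate into $\Delta$. ∎

## 8. Proof of Theorem A(3)

Let $\Sigma=\Sigma^0_{g,n}$ with $2g-2+n>0$, and let $\pi=\pi_1(\Sigma)$. The group $\mathrm{Mod}(\Sigma)$ embeds in $\mathrm{Out}(\pi)$ [FM, Chapter 8], and hence in $\mathrm{Out}(\widehat\pi)$ by (FN). For $B\le S_n$, let $\mathrm{Mod}_B(\Sigma)$ be the group of mapping classes that permute the punctures by an element of $B$.

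**Proposition 8.1.** *Every finite $p$-subgroup $P$ of the closure of $\mathrm{Mod}_B(\Sigma)$ in $\mathrm{Out}(\widehat\pi)$ is isomorphic to a subgroup of $\mathrm{Mod}_B(\Sigma)$.*

*Proof.* Let $t_1,\dots,t_n\in\pi$ be positively oriented loops around the punctures. Put $q=p^2$ and

$$\Delta=\pi/\langle\!\langle t_1^q,\dots,t_n^q\rangle\!\rangle.$$

Since $q\geq4$, this is a cocompact Fuchsian group.

It has a finite $p$-quotient in which the $t_i$ have order $q$ and the subgroups $\langle t_i^{q/p}\rangle$ are pairwise non-conjugate. For $n\ge3$, take $H_1(\Sigma,\mathbb Z/q)$. For $n=1,2$ we have $g\ge1$. Then for each $i$ there is a map to the Heisenberg group over $\mathbb Z/q$ that sends $t_i$ to a generator of the centre and kills any other $t_j$. Take the product of these maps.

It follows that $\widehat\Delta$ has an open characteristic subgroup $\Pi$ that is a pro-$p$ surface group. It also follows that the $t_i$ are pairwise non-conjugate in $\widehat\pi$. By continuity, $P$ permutes their conjugacy classes through $B$.

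We thus get a map $P\to\mathrm{Out}(\widehat\Delta)$. Its kernel acts trivially on $H_1(\Delta,\mathbb Z/q)=H_1(\pi,\mathbb Z/q)$, so it is trivial by (FN).

Let $E$ be the preimage of $P$ in $\mathrm{Aut}(\widehat\Delta)$. By Lemma 7.1, $E$ contains $\widehat\Delta$ as a normal subgroup with quotient $P$, and $C_E(\Pi)=1$. Every element of $E$ is a limit of automorphisms induced by orientation-preserving homeomorphisms of the orbifold $\mathbb H^2/\Delta$. These lift to the surface $\mathbb H^2/(\Delta\cap\Pi)$ and preserve its orientation. So $E$ acts trivially on $H^2(\Pi,\mathbb Z_p)$.

By Theorem C, $E=\widehat{\Delta'}$ for a cocompact Fuchsian group $\Delta'$. The subgroup $\Delta''=\Delta'\cap\widehat\Delta$ has pro-$p$ completion $\widehat\Delta$. The group $P=\Delta'/\Delta''$ acts faithfully on the orbifold $O=\mathbb H^2/\Delta''$ by orientation-preserving isometries. It remains to identify $O$.

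The rank of $H_1(\widehat\Delta,\mathbb Z_p)$ shows that $O$ has genus $g$. Since $E=\widehat\Delta\,\Delta'$, Theorem C shows that each $t_i$ is $\widehat\Delta$-conjugate into $\Delta''$, and hence into the group of a cone point $x_i$ of $O$. The $x_i$ are distinct, because cone groups are cyclic and the $\langle t_i^{q/p}\rangle$ are pairwise non-conjugate. Each $x_i$ has order at least $q$. Finally,

$$\chi(\Delta'')=\frac{\chi(\Pi)}{[\widehat\Delta:\Pi]}=\chi(\Delta).$$

So the $x_i$ have order exactly $q$, and there are no other cone points.

Thus $P$ acts faithfully on $O\setminus\{x_1,\dots,x_n\}\cong\Sigma$. It permutes the $x_i$ as it permutes the classes of the $t_i$, that is, through $B$. A finite group of orientation-preserving homeomorphisms of a surface of negative Euler characteristic injects into the mapping class group. ∎

Proposition 8.1 and Corollary 5.1 give SAC for every $\mathrm{Mod}_B(\Sigma)$. The choices $B=S_n$ and $B=1$ give the full and the pure mapping class group. For the remaining surfaces without boundary, these groups are finite or equal to $\mathrm{SL}_2(\mathbb Z)$.

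Now let $b\ge1$. Glue a disc with $2g+3$ punctures to each boundary component of $\Sigma^b_{g,n}$, obtaining a surface $\Sigma'$. This embeds $\mathrm{Mod}(\Sigma^b_{g,n})$ in $\mathrm{Mod}_B(\Sigma')$, where $B$ is the group of permutations fixing the new punctures [FM, §3.6].

The group $\mathrm{Mod}_B(\Sigma')$ is torsion-free. Indeed, a mapping class of finite order is realised by a conformal automorphism, and a non-trivial automorphism of a closed surface of genus $g$ has at most $2g+2$ fixed points. So all von Neumann ranks over $\mathrm{Mod}_B(\Sigma')$ are integers, and the same holds for its subgroups. This completes the proof of Theorem A. ∎
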